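\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\ve{\varepsilon}
\def\div{\mathop{\rm div}}
\def\qed{\hfill$\square$\medskip}
\def\step#1{\medskip\noindent{\bf #1.}\ }

\begin{document}

\title{\bf Steady Planar Flows that Dissipate\\ Every Nonstationary Scalar}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct steady, divergence-free velocity fields on the two-dimensional torus, H\"older continuous with every exponent less than one, for which every initial datum that is not a steady state is dissipated anomalously. This answers a question of Johansson and Sorella. In the main example, the energy lost in unit time is at least a fixed fraction of the squared distance from the datum to the functions of the stream function, uniformly in the diffusivity. As a consequence we obtain stationary solutions of the three-dimensional Navier--Stokes equations with bounded energy, with forces converging in a H\"older norm, and with a dissipation rate bounded below as the viscosity tends to zero. The proofs use the passage time along streamlines as a test function.
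\end{abstract}

\section{Introduction}

Consider a scalar which is carried by a steady, divergence-free field $b$ on the torus $\T^2=\R^2/\Z^2$, and is subject to a small diffusion:
\begin{equation}\label{AD}
\partial_t\theta+b\cdot\nabla\theta=\kappa\Delta\theta,\qquad \theta(0)=\theta_0 .
\end{equation}
Writing $\|\cdot\|$ for the $L^2$ norm, the energy lost up to time $T$ is
\begin{equation}\label{D}
D_\kappa(T)=\kappa\int_0^T\|\nabla\theta(t)\|^2\,dt=\frac12\Big(\|\theta_0\|^2-\|\theta(T)\|^2\Big).
\end{equation}

\begin{definition}
A datum $\theta_0\in L^2$ is a {\bf steady state} if $\div(\theta_0b)=0$ in the sense of distributions. It is {\bf dissipated anomalously} if $\limsup_{\kappa\to0}D_\kappa(1)>0$.
\end{definition}

In two dimensions $b=\nabla^\perp H=(\partial_2H,-\partial_1H)$, where the stream function $H$ is multivalued if $b$ has nonzero mean. Functions of $H$ are steady states, and they are never dissipated anomalously. Johansson and Sorella \cite{JS} constructed the first steady planar field which dissipates some datum anomalously. In \cite[Remark 1.2]{JS} they asked whether a single such field can dissipate {\em every} datum which is not a steady state. The goal of this paper is to show that it can, with a quantitative estimate.

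Let $\Pi$ be the orthogonal projection of $L^2$ onto the closure of the smooth functions of $H$. We construct a field $b$, of class $C^\alpha$ for all $\alpha<1$, such that
\begin{equation}\label{main}
D_\kappa(1)\ \ge\ c\,\|\theta_0-\Pi\theta_0\|^2\qquad\hbox{for all }\ \theta_0\in L^2,\quad 0<\kappa\le1 .
\end{equation}
Apart from the constant $c>0$ this is optimal, because $\limsup_{\kappa\to 0} D_\kappa(1)\le\frac12\|\theta_0-\Pi\theta_0\|^2$. The construction has three further consequences.
\begin{itemize}
\item Solutions with $\Pi\theta_0=0$ decay at a rate independent of $\kappa$. On an infinite-dimensional invariant subspace the rate is exponential.
\item The field in (\ref{main}) has nonzero mean. A variant with single-valued $H$ also satisfies $\liminf_{\kappa\to0}D_\kappa(1)>0$ for every datum which is not a steady state.
\item The forced Navier--Stokes equations on $\T^3$ have smooth {\em stationary} solutions $v_\nu$, bounded in $L^2$, whose forces converge in a H\"older norm and for which $\nu\|\nabla v_\nu\|^2\ge c$ as $\nu\to0$.
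\end{itemize}

The guiding idea comes from the work of Bressan, Mazzola and Nguyen \cite{BMN} on a scalar ODE $\dot x=f(x)$ without uniqueness. They describe a flow by its passage times. For a deterministic flow, the time needed to cross an interval is $\int dy/f$ plus an atomless measure on the zeros of $f$. A positive time spent at a single zero cannot be deterministic: in a Markov flow it is an exponential random variable. The following example shows that such a waiting time destroys energy.

\begin{example}\label{ex}{\rm
Particles travel with unit speed on a circle of length $L$, and wait at the origin for an exponential time with mean $m$. The invariant measure is $dy+m\delta_0$. A density with respect to this measure is a pair $(\theta(t,y),\theta_*(t))$, which evolves by
$$\partial_t\theta+\partial_y\theta=0,\qquad \theta(t,0+)=\theta_*,\qquad m\,\dot\theta_*=\theta(t,L-)-\theta_* .$$
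Hence
$$\frac d{dt}\Big(\int_0^L\theta^2dy+m\theta_*^2\Big)=-\big(\theta(t,L-)-\theta_*\big)^2 .$$
Only constant densities conserve their energy on a time interval longer than $L$.}
\end{example}

On each streamline of a planar field, the equation $\dot x=b(x)$ is a scalar ODE. We design $b$ so that all of these ODEs resemble Example~\ref{ex}, with uniform constants. The field vanishes on a set $K$, made of two closed curves of positive area, and has three features.
\begin{itemize}
\item[\bf(P1)] The passage time between consecutive visits to $K$ is bounded, uniformly over all streamlines.
\item[\bf(P2)] A piece of $K$ of diameter $\ell$ has area of order $\ell^2$ and is crossed by a flux of order $\ell^2$. The area of $K$ thus plays the role of the atom $m\delta_0$.
\item[\bf(P3)] The channels which carry a flux larger than $\ell^2$ toward $K$ stay at a distance of order $\ell$ from those which carry it away.
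\end{itemize}
We do not identify the limit of the diffusion process, and we do not use the classification theorem of \cite{BMN}. Instead, the two parts of the passage time, regularized at the scale $\ell\approx\sqrt\kappa$, serve as weights in the energy identity. Property {\bf(P3)} is what makes this regularization possible.

\medskip
The paper proceeds as follows. Section~\ref{s2} recalls some standard identities. The field is constructed in Section~\ref{s3}, and the weights in Section~\ref{s4}. In Section~\ref{s5}, Theorem~\ref{t1} gives (\ref{main}) and the decay estimates, while Theorem~\ref{t2} treats the case of a single-valued stream function. Theorem~\ref{t3} in Section~\ref{s6} concerns the Navier--Stokes equations.

\medskip
Anomalous dissipation by time-dependent fields was established in \cite{DEIJ,CCS}, and for large classes of data in \cite{AV,EL,HR}. The steady planar case was raised in \cite{EL}, and is much more rigid. For Lipschitz fields the dissipation time is at least of order $\kappa^{-1/3}$ \cite{BCM}. Anomalous dissipation requires the weak Sard property of \cite{ABC} to fail, which rules it out for typical random fields \cite{BBDM}. Such a failure is not sufficient \cite{Pap}. The closest earlier work is \cite{JS}, where the result concerns one datum and a $\limsup$. As in \cite{ABC2,JS}, we use a critical set of positive area. Our geometry combines Osgood's curve \cite{Os}, Whitney's function which is not constant on a critical arc \cite{Wh}, and a snake similar to the one in \cite{ACM}. The use of a weight which increases along trajectories is the classical virial method.

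For the forced Navier--Stokes equations we follow the framework and the dimensional reduction of \cite{BDL}. Anomalous dissipation on a finite time interval with time-independent forces was obtained in \cite{JS}, and long time averages with time-dependent forces were treated in \cite{Ch}. We know of no earlier example with stationary solutions and forces converging in a H\"older norm.

\section{Review of the advection-diffusion equation}\label{s2}

Throughout, $C$ and $c$ denote positive constants independent of $\kappa$, of the generation $n$ introduced below, and of the functions being estimated.

Let $b$ be bounded and divergence-free, and set $A=b\cdot\nabla-\kappa\Delta$. For $\theta_0\in L^2$, problem (\ref{AD}) has a unique solution $\theta(t)=e^{-tA}\theta_0$ in $C([0,T];L^2)\cap L^2(0,T;H^1)$. The semigroup is a contraction in $L^2$, and its adjoint is the semigroup of the field $-b$. For each Lipschitz function $a$,
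\begin{equation}\label{loc}
\frac d{dt}\int a\,\theta^2=\int\theta^2\,b\cdot\nabla a-2\kappa\int\nabla\theta\cdot\nabla(a\theta).
\end{equation}
The average $u=\int_0^1\theta\,dt$ belongs to $H^2$ and satisfies $Au=\theta_0-\theta(1)$.

Let $R$ be a rectangle with sides in $[\ell/2,2\ell]$, and let $e_R$ be the mean of a function $e$ on $R$. If $0\le\psi\le C\ell^{-2}$ and $\int_R\psi=1$, the trace and Poincar\'e inequalities give
\begin{equation}\label{poin}
\int_{\partial R}|e-e_R|\le C\int_R|\nabla e|,\qquad
\|u\|_{L^2(R)}\le C\ell\Big|\int_R u\psi\Big|+C\ell\,\|\nabla u\|_{L^2(R)} .
\end{equation}

\section{A flow across curves of positive area}\label{s3}

Fix a small $\ve_0>0$, and for $n\ge0$ set
$$\ell_n=\tfrac14\,5^{-n},\qquad q_n=4\ell_n^2,\qquad \ve_n=\frac{\ve_0}{(n+1)^2},\qquad w_n=\ve_n\ell_n .$$
Notice that $\frac1{20}\le w_{n+1}/w_n\le\frac15$. By convention, $\ell_{-1}=\ve_{-1}=w_{-1}=1$. All choices below are made invariant under the translation by $(\frac12,0)$.

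\begin{definition}
A {\bf tile} of generation $n$ is a closed rectangle $R$, with sides parallel to the axes, together with two segments lying on two different sides: the entry and exit {\bf doors}. Its {\bf core} is the rectangle obtained by moving each side inward by $w_n$. A {\bf bridge} is the rectangle of thickness $w_n$ which joins a door to the core. The {\bf body} $R^\sharp$ is the union of the core and the two bridges.
\end{definition}

The tiles of generation $0$ are the squares $[\frac18,\frac38]\times[\frac i4,\frac{i+1}4]$ and their translates by $(\frac12,0)$. Their doors are the middle fifths of the horizontal sides. They form two closed chains, which we travel upward.

Given a tile, cut its core into five columns and five rows. If there is a door on a horizontal side, the middle column continues this door, and each of the two remaining parts is bisected. Otherwise the five columns are equal. The rows are chosen in the same way. Attach each bridge to the small rectangle next to it. The resulting $25$ rectangles are the {\bf children} of $R$, and their union is $R^\sharp$. Up to a symmetry, $R$ is entered from the left and exited on the right or at the bottom. We order the children accordingly, by one of the tables
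$$
\begin{array}{|ccccc|}\hline
17&18&19&20&21\\ 16&15&14&23&22\\ 1&2&13&24&25\\ 4&3&12&11&10\\ 5&6&7&8&9\\ \hline
\end{array}
\qquad\qquad
\begin{array}{|ccccc|}\hline
3&4&5&6&7\\ 2&17&16&15&8\\ 1&18&19&14&9\\ 22&21&20&13&10\\ 23&24&25&12&11\\ \hline
\end{array}
$$
The children of all tiles form two chains of generation $n+1$, in which consecutive rectangles share a segment. The door between them is the middle fifth of this segment. On the covering plane we number the tiles of a chain by $i\in\Z$, so that the children of tile $i$ have the numbers $25i,\dots,25i+24$.

If a child has its doors on opposite sides, these doors face each other exactly, so the construction can be iterated. Each door of generation $n$ is within $Cw_n$ of the middle fifth of its side. Hence each side of a child is $\frac15(1+O(\ve_n))$ times the parallel side of its parent. Since $\sum\ve_n\le2\ve_0$, for $\ve_0$ small all sides of generation $n$ lie in $[\ell_n/2,2\ell_n]$.

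Let $V_n$ be the union of the tiles of generation $n$, let $U_n\subset V_n$ be the union of their bodies, and set
$$K=\bigcap_{n}U_n .$$
Since $V_{n+1}=U_n$ and $|U_n|\ge(1-C\ve_n)|V_n|$, we have $|K|>0$. Two bodies of the same generation meet only along a common door. Thus each of the two components of $U_n$ is an annulus, bounded by a left and a right polygonal curve. We call these the {\bf walls} of generation $n$. The set $U_{n+1}$ is at distance at least $w_{n+1}$ from them.

The walls cut $\T^2\setminus K$ into annuli, whose closures we call {\bf strips}. Two strips of generation $-1$ make up the complement of $U_0$, and four strips of generation $n$ make up $U_n\setminus U_{n+1}$. We first define a flow which crosses each strip from left to right.

\begin{lemma}\label{l1}
On the $cw_n$-neighborhood of each strip $S$ of generation $n\ge-1$ there are smooth functions $P_S,\tau_S$, with $P_S-x_2$ and $\tau_S$ periodic in $x_2$, such that:
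\begin{itemize}
\item[(a)] $\nabla^\perp P_S\cdot\nabla\tau_S\ge c/\ve_n$, \ $|\tau_S|\le C$, \ $|\nabla\tau_S|\le C/w_n$.
\item[(b)] Within distance $cw_n$ of any side of a wall of $S$ one has $\nabla^\perp P_S\cdot{\bf n}\ge c\,\ell_n$. Here $\bf n$ is the unit normal of that side which points to the right of the wall.
\item[(c)] $|\nabla^kP_S|\le C\ve_n^{-2k}\ell_n^{2-k}$ for $k=1,2,3$.
\item[(d)] If $n\ge0$, then $|P_S-iq_n|\le Cq_n$ near the $i$-th tile, and $P_S=iq_n$ along its entry door. If $n=-1$, then $P_S=x_2$ in the band $|x_1|\le\frac1{16}$ and near the lines $x_2\in\frac14\Z$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
{\bf 1.} Let $n\ge0$, let $R$ be the $i$-th tile of a chain, and let $L$ be the part of $S$ in $R$. This is a Jordan polygon, bounded by an arc of each wall of $S$ and by one segment of each door. We map it to a model which does not depend on $n$.

Draw the vertical lines through the sides of the children and of their cores, and through the ends of the middle fifth of each column. Call their abscissas $s_0<\dots<s_N$, and proceed in the same way with horizontal lines. All vertices of $L$ lie on this grid. The order of the lines depends only on the position of the doors of $R$ and on the table used. The gaps $s_{j+1}-s_j$ lie between $w_{n+1}$ and $2\ell_n$. Since $L$ misses the interior of the cores of the children, every grid rectangle in $L$ has a side of length at most $w_n$.

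Fix a smooth bump $\omega\ge0$ with unit integral, supported in $]\frac14,\frac34[$. Define $f$ by $f(0)=s_0$ and
$$f'(t)=\frac{w_{n+1}}2+\sum_j\Big(s_{j+1}-s_j-\frac{w_{n+1}}2\Big)\,\omega(t-j),$$
so that $f(j)=s_j$. Define $g$ in the same way from the horizontal lines, and let $F(t_1,t_2)=(f(t_1),g(t_2))$. Then $L=F(\widehat L)$, where $\widehat L$ belongs to a fixed finite list of polygons with integer vertices. Moreover
\begin{equation}\label{fg}
\tfrac12w_{n+1}\le f',g'\le C\ell_n,\qquad f'g'\le Cw_n\ell_n\ \hbox{ within distance $\tfrac14$ of }\widehat L .
\end{equation}
The higher derivatives of $f$ and $g$ are $O(\ell_n)$.

\step2 Fix a model $\widehat L$. Near its boundary choose a smooth vector field $X$ which is transversal to every side of the two wall arcs, points to their right, and is a constant unit vector parallel to the door near each door. Inside $\widehat L$, close to each wall arc, choose a smooth arc transversal to $X$. These two arcs and the doors bound a smooth quadrilateral. By the smooth Schoenflies theorem and the uniqueness of collars, it is the image of a square under a diffeomorphism which, near the boundary, maps horizontal lines to trajectories of $X$. Thus $X$ extends to a nonvanishing field whose trajectories all cross $\widehat L$ from the left wall to the right wall.

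Label the trajectories by a smooth function $\widehat P$ without critical points, increasing from $0$ on the entry door to $1$ on the exit door. Near each door, take $\widehat P$ to be the coordinate normal to the door, plus a constant. Let $\widehat\tau$ be the time along $X$, normalized so that near each door it is the signed distance from the wall of generation $n$. Then $\nabla^\perp\widehat P$ is a positive multiple of $X$. By compactness, $\nabla^\perp\widehat P\cdot\nabla\widehat\tau\ge c$ on a fixed neighborhood of $\widehat L$, and $\nabla^\perp\widehat P\cdot{\bf n}\ge c$ on a fixed neighborhood of each side of the wall arcs.

\step3 Near $L$ define
$$P_S=q_n\big(i+\widehat P\circ F^{-1}\big),\qquad \tau_S=\widehat\tau\circ F^{-1}.$$
The definitions in consecutive tiles agree near their common door. Indeed, on both sides the map $F$ has derivative $w_{n+1}/2$ normal to the door, and the grid lines meeting the door are the same. By (\ref{fg}),
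$$\nabla^\perp P_S\cdot\nabla\tau_S\ \ge\ \frac{c\,q_n}{f'g'}\ \ge\ \frac c{\ve_n}.$$
The derivative of $P_S$ along a side of a wall is at least $cq_n/\ell_n$, which gives (b). The remaining bounds follow from $|\nabla^kF^{-1}|\le C\ell_n^{k-1}w_n^{1-2k}$.

For $n=-1$, cut the strips along the lines $x_2\in\frac14\Z$ and $x_1\in\frac12\Z$, and apply Step 2 with no rescaling. Take $X=(1,0)$ near these lines and in the band, and label the trajectories by their height in the band. \qed

We now glue these flows together. Let $\Gamma$ be a wall of generation $n$, and let $r_n=\delta w_n$, where $\delta$ is a small constant. Let $\eta_r$ be a radial mollifier, positive on the open disc of radius $r$ and zero elsewhere. On the cylinder $\R\times\T$, let $\xi_\Gamma$ be the convolution of $\eta_{r_n}$ with the indicator function of the region to the right of $\Gamma$. We call $\{0<\xi_\Gamma<1\}$ the {\bf collar} of $\Gamma$. For $\delta$ small the collars are disjoint, those of generation $n$ lie in $V_n$, and Lemma~\ref{l1} applies on each collar for both adjacent strips $S'$ (on the left) and $S''$ (on the right).

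Fix a smooth $\Theta:[0,1]\to[0,1]$, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Define
\begin{equation}\label{H}
H=\big(1-\Theta(\xi_\Gamma)\big)P_{S'}+\Theta(\xi_\Gamma)P_{S''}\quad\hbox{on the collar of }\Gamma,
\end{equation}
and $H=P_S$ on the rest of each strip $S$. If $x\in K$ lies in nested tiles with numbers $i_n$, set $H(x)=\lim i_nq_n$. Then $H-x_2$ is periodic, with period $\frac12$ in $x_1$. We set $b=\nabla^\perp H$.

\begin{proposition}\label{p1}
For every $\alpha<1$ one has $b\in C^\alpha(\T^2)$. The field vanishes on $K$ and is smooth elsewhere, with
\begin{equation}\label{reg}
|\nabla^kb(x)|\le C_\alpha\,{\rm dist}(x,K)^{\alpha-k},\qquad k=0,1,2 .
\end{equation}
On the body of the $i$-th tile of generation $n$ one has $|H-iq_n|\le Cq_n$. On its entry door, outside the collars of generation $n$, one has $H=iq_n$. Finally, for each wall $\Gamma$ of generation $n$,
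\begin{equation}\label{cross}
b\cdot\nabla\xi_\Gamma\ge0,\qquad b\cdot\nabla\xi_\Gamma\ge c/\ve_n\quad\hbox{where }\ \tfrac18\le\xi_\Gamma\le\tfrac78 .
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
{\bf 1.} The two statements on the values of $H$ follow from Lemma~\ref{l1}(d). For the second one, observe that the middle part of a door is again a door at every later generation. The later collars meet the door only where their walls cross it, and there both functions in (\ref{H}) equal $iq_n$.

\step2 On a collar of generation $n$ we have $|P_{S'}-P_{S''}|\le Cq_n$ and $|\nabla^k\xi_\Gamma|\le Cw_n^{-k}$. Hence $|\nabla^kH|\le C\ve_n^{-2k}\ell_n^{2-k}$ on the strips of generation $n$, for $k=1,2,3$. On these strips $w_{n+2}\le{\rm dist}(x,K)\le C\ell_n$. Since $\ve_n^{-1}$ grows only polynomially in $n$, this yields (\ref{reg}).

Let $x\in K$ and $w_{n+2}\le|x-y|<w_{n+1}$. The segment $[x,y]$ lies in $U_n$, within at most two consecutive bodies. Therefore
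$$|H(y)-H(x)|\le Cq_n\le C_\alpha|x-y|^{1+\alpha},$$
and $\nabla H(x)=0$. To estimate $|b(x)-b(y)|$ for arbitrary points, use (\ref{reg}) with $k=1$ if $|x-y|\le\frac12{\rm dist}(x,K)$, and with $k=0$ otherwise. This shows $b\in C^\alpha$.

\step3 We have $\nabla\xi_\Gamma(x)=\int_\Gamma\eta_{r_n}(x-y)\,{\bf n}(y)\,ds(y)$. When (\ref{H}) is differentiated, the term containing $\Theta'$ contributes to $b$ a vector orthogonal to $\nabla\xi_\Gamma$. Thus Lemma~\ref{l1}(b) gives
$$b\cdot\nabla\xi_\Gamma(x)\ \ge\ c\,\ell_n\int_\Gamma\eta_{r_n}(x-y)\,ds(y).$$
If $\frac18\le\xi_\Gamma(x)\le\frac78$, then $\Gamma$ passes within $(1-c)r_n$ of $x$, and the integral is at least $c/r_n$. This proves (\ref{cross}). \qed

\section{Passage times as weights}\label{s4}

Fix a smooth periodic function $\beta=\beta(x_1)\ge0$ with $\int_0^1\beta=1$, supported in the band $|x_1|<\frac1{16}$. There $H=x_2$ and $b=(1,0)$. Let $B$ be a primitive of $\beta$, so that $b\cdot\nabla B=\beta$.

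The next result contains most of what we need about $b$. Inequality (\ref{I1}) controls a density by its mass in the band, and (\ref{I2}) by its mass near $K$.

\begin{proposition}\label{p2}
Let $0<\kappa\le1$ and $\rho=\sqrt\kappa$. There exist a set $V\supset K$, Lipschitz functions $a_1,a_2$ with $|a_j|+\rho|\nabla a_j|\le C$, and a linear map $M$ from $L^2$ to a Euclidean space, with the following properties. For every $e\ge0$ in $W^{1,1}(\T^2)$,
\begin{align}
\int e&\ \le\ \int e\,b\cdot\nabla a_1+C\int\beta e+C\rho\int|\nabla e|,\label{I1}\\
\int e&\ \le\ \int e\,b\cdot\nabla a_2+C\int_V e+C\rho\int|\nabla e|.\label{I2}
\end{align}
For every $u\in H^1(\T^2)$,
\begin{equation}\label{I3}
|Mu|\le C\|u\|,\qquad \|u\|_{L^2(V)}\le C|Mu|+C\rho\|\nabla u\|,\qquad |M(Au)|\le C\rho\|\nabla u\| .
\end{equation}
\end{proposition}

\noindent{\bf Proof.} Choose $n\ge1$ with $\ell_n\le\rho/20<\ell_{n-1}$, and set $V=V_n$.

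\step1 We first construct the analogue of $\int dy/f$, the time spent outside $K$. Fix a smooth $\zeta:[0,1]\to[0,1]$, equal to $0$ on $[0,\frac34]$ and to $1$ on $[\frac78,1]$. Let $S$ be a strip of generation $k$, with left wall $\Gamma$ and right wall $\Gamma'$. On the cylinder $\R\times\T$ define
$$T_S=\ve_k\Big[\zeta(\xi_\Gamma)\,\zeta(1-\xi_{\Gamma'})\,\tau_S+\Lambda\,(\xi_\Gamma+\xi_{\Gamma'})\Big],$$
where $\Lambda$ is a large constant. Outside $S$ and its two collars, $T_S$ equals $0$ on the left and $2\Lambda\ve_k$ on the right. Moreover $|\nabla T_S|\le C/\ell_k$. Where the product of the two cutoffs does not vanish, $b=\nabla^\perp P_S$. Hence Lemma~\ref{l1}(a) gives
$$b\cdot\nabla T_S\ \ge\ c\,\zeta(\xi_\Gamma)\,\zeta(1-\xi_{\Gamma'})+\ve_k(\Lambda-C)\big(b\cdot\nabla\xi_\Gamma+b\cdot\nabla\xi_{\Gamma'}\big).$$
Take $\Lambda\ge C+1$. By (\ref{cross}), $b\cdot\nabla T_S\ge0$ everywhere, and $b\cdot\nabla T_S\ge c$ on the set $\{\xi_\Gamma\ge\frac18,\ \xi_{\Gamma'}\le\frac78\}$.

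As $S$ ranges over the strips of generation $k<n$, these sets cover the complement of $V$. Add up the corresponding functions $T_S$, modulo constants. The sum increases by at most $C\sum_k\ve_k\le C$ over one period in $x_1$. Subtracting this multiple of $B$, we obtain a function $\tau$ on $\T^2$ with
\begin{equation}\label{tau}
|\tau|+\rho|\nabla\tau|\le C,\qquad b\cdot\nabla\tau\ \ge\ c\,{\bf 1}_{\T^2\setminus V}-C\beta .
\end{equation}

\step2 Next we construct the analogue of the waiting time. Measured inside $U_n$, the distance between the left and the right wall is at least $c\ell_n$. Hence there is a function $\phi$ on $U_n$, with $|\nabla\phi|\le C/\ell_n$, which equals $0$ near the left walls and $1$ near the right walls, including on their collars.

Let $R$ be the $i$-th tile, and $h=H-iq_n$. On the part of $\partial R^\sharp$ where $\phi$ is not locally constant, Proposition~\ref{p1} gives $h=0$ on the entry door and $h=q_n$ on the exit door. Stokes' theorem yields
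$$\int_{R^\sharp}e\,b\cdot\nabla\phi\ =\ q_n\int_{\rm exit\ door}e\,d\phi+\int_{R^\sharp}h\,de\wedge d\phi ,$$
where the door is oriented from left to right, so that $\int d\phi=1$. By (\ref{poin}) and the bound $|h|\le Cq_n$,
$$\Big|\int_{R^\sharp}e\,b\cdot\nabla\phi-q_ne_R\Big|\ \le\ C\ell_n\int_R|\nabla e| .$$
Since $e\ge0$ and $q_n$ is comparable to $|R|$, summing over the tiles gives
\begin{equation}\label{phi}
c\int_Ve-C\rho\int|\nabla e|\ \le\ \int_{U_n}e\,b\cdot\nabla\phi\ \le\ C\int_Ve+C\rho\int|\nabla e| .
\end{equation}

\step3 Add integers to $\phi$ on the components of $U_n$ in the cylinder, and extend it by constants in between, so that it becomes continuous. It then increases by $2$ over one period. The function $\sigma=\phi-2B$ is periodic, satisfies $|\sigma|+\rho|\nabla\sigma|\le C$, and
$$b\cdot\nabla\sigma={\bf 1}_{U_n}\,b\cdot\nabla\phi-2\beta .$$
By (\ref{tau}) and the lower bound in (\ref{phi}), a large multiple of $\tau+\sigma$ satisfies (\ref{I1}). Now choose $\Lambda'$ so that $2\Lambda'$ exceeds the coefficient of $\beta$ in (\ref{tau}). By the upper bound in (\ref{phi}), a large multiple of $\tau-\Lambda'\sigma$ satisfies (\ref{I2}).

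\step4 For each tile $R$ of generation $n$, choose a smooth $\psi_R\ge0$ supported in the core, with $\int\psi_R=1$ and $\psi_R+\ell_n|\nabla\psi_R|\le C\ell_n^{-2}$. Let $Mu$ be the vector with components $\ell_n\int u\psi_R$. The first bound in (\ref{I3}) is clear, and the second follows from (\ref{poin}). With $h$ as in Step 2, an integration by parts gives
$$\Big|\int\psi_R\,b\cdot\nabla u\Big|=\Big|\int h\,\nabla^\perp\psi_R\cdot\nabla u\Big|\le C\|\nabla u\|_{L^2(R)} .$$
Since $\kappa\le C\ell_n^2$, the term $\kappa\int\nabla\psi_R\cdot\nabla u$ obeys the same bound. Summing the squares, we obtain the third estimate. \qed

\begin{remark}\label{r1}{\rm
The proposition also holds for $-b$, with $-a_j$ in place of $a_j$. Next, let $g\ge0$ be Lipschitz and periodic. Then $\int g(H)\,b\cdot\nabla a_1=0$. Taking $e=g(H)$ in (\ref{I1}) and letting $\rho\to0$, we find
\begin{equation}\label{dens}
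\int_{\T^2}g(H)\ \le\ C\int_0^1g .
\end{equation}
In particular, if $G\in H^1(\T)$, then $G(H)\in H^1(\T^2)$ and $\|\nabla G(H)\|\le C\|G'\|$.}
\end{remark}

\section{Dissipation of all nonstationary data}\label{s5}

We show that a solution which dissipates little is almost stationary, and that an almost stationary solution is almost a function of $H$. In both lemmas $0<\kappa\le1$ and $\rho=\sqrt\kappa$.

\begin{lemma}\label{lA}
There is an integer $T_0$, independent of $\kappa$, such that every solution of (\ref{AD}) satisfies
$$\sup_{0\le s\le T_0}\|\theta(s)-\theta_0\|^2\ \le\ C\,D_\kappa(T_0).$$
\end{lemma}

\noindent{\bf Proof.} Let $T\ge1$, $D=D_\kappa(T+1)$ and $s\in[0,1]$. The function $v(t)=\theta(t+s)-\theta(t)$ solves the same equation, and $\kappa\int_0^T\|\nabla v\|^2\le4D$. By (\ref{I3}),
$$|Mv(t)|=\Big|\int_t^{t+s}M(A\theta)\Big|\le C\sqrt D,\qquad\hbox{hence}\qquad \int_0^T\|v\|^2_{L^2(V)}\,dt\le CTD .$$
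Applying (\ref{loc}) to $v$, with $a=a_2$, we get
$$\int_0^T\!\!\int v^2\,b\cdot\nabla a_2\ \le\ C\|v(0)\|^2+CD+C\int_0^T\rho\|\nabla v\|\,\|v\|\,dt .$$
Now use (\ref{I2}) with $e=v(t)^2$, integrate in time, and apply Young's inequality. This gives
$$\int_0^T\|v\|^2\,dt\ \le\ C_1\|v(0)\|^2+CTD ,$$
with $C_1$ independent of $T$. On the other hand, $\|v(t)\|^2\ge\|v(0)\|^2-8D$ on $[0,T]$. Choosing an integer $T\ge2C_1$ and $T_0=T+1$, we conclude that $\|\theta(s)-\theta_0\|^2\le CD$ for $s\le1$. Since the semigroup is a contraction, the triangle inequality extends this bound to $s\le T_0$. \qed

\begin{lemma}\label{lB}
For every $u\in H^2(\T^2)$,
$$\|u-\Pi u\|\ \le\ C\|Au\|+C\rho\|\nabla u\| .$$
\end{lemma}

\noindent{\bf Proof.}
{\bf 1.} Set $f=Au$, $G(x_2)=\int\beta(x_1)u(x_1,x_2)\,dx_1$ and $v=u-G(H)$. By Remark~\ref{r1},
$$\|\nabla v\|\le C\|\nabla u\|,\qquad b\cdot\nabla v=f+\kappa\Delta u .$$
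In the band, $v=u-G(x_2)$ and $\int\beta v\,dx_1=0$. Hence $\beta v=\partial_1W$ for a function $W$ supported in the band, with
$$\|W\|^2+\|\partial_1W\|^2\le C\int\beta v^2,\qquad \|\partial_2W\|\le C\|\nabla u\| .$$
Since $\partial_1v=f+\kappa\Delta u$ in the band,
$$\int\beta v^2=-\int W\,\partial_1v=-\int Wf+\kappa\int\nabla W\cdot\nabla u .$$
It follows that $\int\beta v^2\le C\|f\|^2+C\kappa\|\nabla u\|^2$.

\step2 We have
$$\int v^2\,b\cdot\nabla a_1=-2\int a_1vf+2\kappa\int\nabla u\cdot\nabla(a_1v)\ \le\ C\|v\|\big(\|f\|+\rho\|\nabla u\|\big)+C\kappa\|\nabla u\|^2 .$$
Inserting this and Step 1 in (\ref{I1}), with $e=v^2$, we obtain $\|v\|\le C\|f\|+C\rho\|\nabla u\|$. Finally, $\|u-\Pi u\|\le\|v\|$. \qed

We can now state the main result.

\begin{theorem}\label{t1}
There exists a steady, divergence-free field $b=\nabla^\perp H$ on $\T^2$, of class $C^\alpha$ for all $\alpha<1$, such that the solutions of (\ref{AD}) have the following properties.
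\begin{itemize}
\item[(i)] The bound (\ref{main}) holds. In particular, $\liminf_{\kappa\to0}D_\kappa(1)>0$ for every $\theta_0\in L^2$ which is not a steady state.
\item[(ii)] Let $0<\kappa\le1$. If $\Pi\theta_0=0$, then $\|\theta(t)\|\le C(1+t)^{-1/4}\|\theta_0\|$. If $\theta_0(x_1+\frac12,x_2)=-\theta_0(x_1,x_2)$, then $\|\theta(t)\|\le Ce^{-ct}\|\theta_0\|$.
\item[(iii)] For every $\theta_0\in L^2$ and $T>0$,
$$\Big(\frac12-\frac C{\sqrt T}\Big)\|\theta_0-\Pi\theta_0\|^2\ \le\ \liminf_{\kappa\to0}D_\kappa(T)\ \le\ \limsup_{\kappa\to0}D_\kappa(T)\ \le\ \frac12\|\theta_0-\Pi\theta_0\|^2 .$$
\end{itemize}
\end{theorem}

\noindent{\bf Proof.}
{\bf 1.} Take the field of Section~\ref{s3}, and let $D=D_\kappa(T_0)$ and $u=\int_0^1\theta\,dt$. Then $\kappa\|\nabla u\|^2\le D$. By Lemma~\ref{lA}, both $\|u-\theta_0\|$ and $\|Au\|=\|\theta(1)-\theta_0\|$ are at most $C\sqrt D$. Lemma~\ref{lB} now gives
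$$\|\theta_0-\Pi\theta_0\|\ \le\ \|\theta_0-u\|+\|u-\Pi u\|\ \le\ C\sqrt D .$$
Replace $b$ by $T_0b$ and $\kappa$ by $T_0\kappa$. This rescales the interval $[0,T_0]$ to $[0,1]$ and changes neither $D$ nor $\Pi$. Writing $E=e^{-A}$ for the new time-one map, we have proved
\begin{equation}\label{key}
\|z-\Pi z\|^2+\|z-Ez\|^2\ \le\ C\big(\|z\|^2-\|Ez\|^2\big)\qquad\hbox{for all }z\in L^2 .
\end{equation}
This yields (i), because every function in the range of $\Pi$ is a steady state.

\step2 By Remark~\ref{r1}, (\ref{key}) holds for the adjoint $E^*$ as well. We use a standard argument for contractions. Set $z_k=(E^*)^kz$. The numbers $\|z_k-z_{k+1}\|^2$ are nonincreasing, and by (\ref{key}) their sum is at most $C\|z\|^2$. Hence $\|z_k-z_{k+1}\|\le Ck^{-1/2}\|z\|$. Using (\ref{key}) again,
$$\|z_k-\Pi z_k\|^2\ \le\ C\|z\|\,\|z_k-z_{k+1}\|\ \le\ Ck^{-1/2}\|z\|^2 .$$
Taking adjoints, we obtain $\|E^k(I-\Pi)\|\le Ck^{-1/4}$, which is the first claim in (ii).

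The functions which change sign under the translation by $(\frac12,0)$ form an invariant subspace. They are orthogonal to all functions of $H$. On this subspace (\ref{key}) gives $\|E\|\le1-c$, proving the second claim.

\step3 If $\theta_0=G(H)$ with $G$ smooth, then, as observed in \cite{JS},
$$\frac d{dt}\|\theta-\theta_0\|^2+\kappa\|\nabla\theta\|^2\ \le\ \kappa\|\nabla\theta_0\|^2 ,$$
so that $D_\kappa(T)\to0$. As a function of the datum, $\sqrt{D_\kappa(T)}$ is a seminorm bounded by the $L^2$ norm. Therefore $D_\kappa(T)\to0$ on the whole range of $\Pi$, and it suffices to prove (iii) when $\Pi\theta_0=0$. In that case it follows from (\ref{D}) and (ii). \qed

The field above has nonzero mean. By bending its streamlines into closed loops, we obtain a cellular flow with a single-valued stream function.

\begin{theorem}\label{t2}
There exists a function $\widetilde H:\T^2\to\R$, of class $C^{1,\alpha}$ for all $\alpha<1$, such that the field $\tilde b=\nabla^\perp\widetilde H$ satisfies $\liminf_{\kappa\to0}D_\kappa(1)>0$ for every $\theta_0\in L^2$ which is not a steady state.
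\end{theorem}

\noindent{\bf Proof.}
{\bf 1.} Let $H$ be as in Section~\ref{s3}. It vanishes on the line $y_2=0$, which meets $K$ at the points $y_1\in\frac14+\frac12\Z$. Map the half cylinder $(\R/2\Z)\times[0,\infty[$ onto the punctured unit disc by $y\mapsto e^{i\pi(y_1+iy_2)}$. Four points of $K$ then lie on the unit circle. Map the closed disc onto $Q=[0,\frac12]^2$ by a bi-Lipschitz map which sends these points to the corners and the origin to the center. We choose it to be a smooth diffeomorphism away from the four points, with second derivatives $O(1/r)$ at distance $r$ from them. (In smooth local coordinates, keep the radius and halve the polar angle.) Call $\Psi$ the composition of the two maps, and define
$$\widetilde H=\big(1-e^{-2\pi H}\big)\circ\Psi^{-1}\quad\hbox{on }Q,\qquad \widetilde H=1\ \hbox{ at the center}.$$

This function is $C^{1,\alpha}$ on $Q$. At distance $r$ from a corner, this follows from $|\nabla H|\le Cr^\alpha$ and the bound on the second derivatives. On the annulus at distance $r$ from the center, the periodicity of $H-y_2$ shows that $\nabla\widetilde H$ is $O(r)$ and has H\"older seminorm $O(r^{1-\alpha})$. Since $\widetilde H=0$ on $\partial Q$, odd reflections across the sides extend it to a $C^{1,\alpha}$ function on $\T^2$.

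\step2 Let $g=\chi(\widetilde H)$ on $Q$ and $g=0$ elsewhere, where $\chi$ is smooth with compact support in $]-\infty,1[\,\setminus\{0\}$. Then $\tilde b\cdot\nabla g=0$, and $\Psi^{-1}$ is smooth near the support $Z$ of $g$.

The Jacobian of $\Psi$ is comparable to $e^{-2\pi H}$, with constants independent of $Z$. Moreover, for every function $a$,
$$\tilde b\cdot\nabla(a\circ\Psi^{-1})\,dx=\pm2\pi e^{-2\pi H}\,b\cdot\nabla a\,dy .$$
Given $e\ge0$ supported in $Z$, apply (\ref{I2}) to the periodization of $e^{-2\pi H}e\circ\Psi$. We obtain
\begin{equation}\label{I2t}
\int e\ \le\ \int e\,\tilde b\cdot\nabla\tilde a+C_Z\int_{\Psi(V)}e+C_Z\,\rho\int\big(e+|\nabla e|\big).
\end{equation}
Here $\tilde a$ is a fixed multiple of $a_2\circ\Psi^{-1}$. It satisfies $\rho|\nabla\tilde a|\le C_Z$ on $Z$, and $|\tilde a|\le C_2$ with $C_2$ independent of $Z$.

Step 4 in the proof of Proposition~\ref{p2} applies to the functions $\psi_R\circ\Psi^{-1}$, for the tiles whose image meets $Z$, because $\widetilde H$ oscillates by at most $C_Zq_n$ on their supports. Thus (\ref{I3}) holds for $\tilde b$, with $V$ replaced by $Z\cap\Psi(V)$ and with constants depending on $Z$.

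\step3 Let $T=3C_2$, and assume that $D_\kappa(T+1)\to0$ along a sequence $\kappa\to0$. Fix $s\in[0,1]$ and let $v(t)=\theta(t+s)-\theta(t)$. As in Lemma~\ref{lA}, the integral of $v^2$ over $[0,T]\times(Z\cap\Psi(V))$ tends to zero. By (\ref{loc}) with the weight $g^2$,
$$\|gv(t)\|^2=\|gv(0)\|^2+o(1)\qquad\hbox{uniformly on }[0,T].$$
Using (\ref{I2t}) with $e=g^2v^2$, and (\ref{loc}) with the weight $g^2\tilde a$, we find
$$T\,\|gv(0)\|^2\ \le\ 2C_2\|gv(0)\|^2+o(1).$$
Therefore $g\,(\theta(s)-\theta_0)\to0$ in $L^2$.

The same holds in the other three squares. By (\ref{dens}) the set $\{\widetilde H=0\}$ is null, so the sets $\{g\ne0\}$ cover $\T^2$ up to a null set. Hence $\theta(s)\rightharpoonup\theta_0$ for all $s\in[0,1]$. Passing to the limit in (\ref{AD}), we see that $\theta_0$ is a steady state. Multiplying $\widetilde H$ by $T+1$ rescales the time interval to $[0,1]$. \qed

\section{Stationary solutions of the Navier--Stokes equations}\label{s6}

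Since Lemma~\ref{lB} is uniform in $\kappa$, it also controls stationary problems.

\begin{theorem}\label{t3}
Let $0<\gamma<1$. There exist $F\in C^\gamma(\T^3;\R^3)$ and, for every sufficiently small $\nu>0$, smooth time-independent fields $v_\nu,F_\nu$ on $\T^3$ which solve
$$v_\nu\cdot\nabla v_\nu+\nabla p_\nu=\nu\Delta v_\nu+F_\nu,\qquad \div v_\nu=0,$$
with $p_\nu=0$, and satisfy
$$\|v_\nu\|\le C,\qquad \lim_{\nu\to0}\|F_\nu-F\|_{C^\gamma}=0,\qquad \nu\|\nabla v_\nu\|^2\ge c>0 .$$
\end{theorem}

\noindent{\bf Proof.}
{\bf 1.} Let $b$ be the field of Section~\ref{s3}, and choose $\alpha<1$ with $3\alpha-2>\gamma$. Set $\kappa=\nu$, $\rho=\sqrt\nu$, $r=\rho^{1/\alpha}$ and $b_\nu=b*\eta_r$. Then $\|b_\nu-b\|_{L^\infty}\le C\rho$.

Let $g=\cos2\pi x_1$, and let $u$ be the unique solution with zero mean of
$$b_\nu\cdot\nabla u-\nu\Delta u=g\qquad\hbox{on }\T^2 .$$
It is smooth. The fields
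$$v_\nu=(b_\nu,\,u),\qquad F_\nu=\big(b_\nu\cdot\nabla b_\nu-\nu\Delta b_\nu,\ g\big),$$
which do not depend on $x_3$, solve the equations with zero pressure.

\step2 By uniqueness, $u$ changes sign under the translation by $(\frac12,0)$. Hence $\Pi u=0$. Moreover $\|Au-g\|\le C\rho\|\nabla u\|$ and $\rho^2\|\nabla u\|^2=\int gu$. Lemma~\ref{lB} yields
$$\|u\|\le C\|g\|+C\|g\|^{1/2}\|u\|^{1/2},$$
so that $\|u\|\le C$. On the other hand, by (\ref{I3}),
$$\|g\|_{L^2(K)}\ \le\ C|Mg|+C\rho\ \le\ C|M(Au)|+C\|Au-g\|+C\rho\ \le\ C\rho\|\nabla u\|+C\rho .$$
The left-hand side is positive, because $|K|>0$. Therefore $\nu\|\nabla u\|^2\ge c$ for small $\nu$.

\step3 It remains to study the forces. First,
$$\|\nu\Delta b_\nu\|_{C^\gamma}\le C\nu\,r^{\alpha-2-\gamma}=Cr^{3\alpha-2-\gamma}\to0 .$$
Next, set $d(x)={\rm dist}(x,K)+r$. By (\ref{reg}), $|\nabla^kb_\nu|\le Cd^{\,\alpha-k}$ for $k=0,1,2$. Thus $N_\nu=b_\nu\cdot\nabla b_\nu$ satisfies
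$$|N_\nu|\le Cd^{\,2\alpha-1},\qquad |\nabla N_\nu|\le Cd^{\,2\alpha-2}.$$
As in the proof of Proposition~\ref{p1}, these bounds show that $N_\nu$ is bounded in $C^{2\alpha-1}$. It converges to $\div(b\otimes b)$ in the sense of distributions, and hence in $C^\gamma$, since $\gamma<2\alpha-1$. The theorem follows with $F=(\div(b\otimes b),\,g)$. \qed

\begin{remark}{\rm
As in \cite{BDL,JS}, the forces $F_\nu$ depend on the viscosity. Theorem~\ref{t3} says nothing about a force independent of $\nu$, nor about the stability of the solutions $v_\nu$.}
\end{remark}

\end{document}
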